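\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\BH}{\mathbb{B}(\mathcal{H})}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dom}{\operatorname{dom}}

\title{The Kadison Kastler conjecture for Cartan pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that sufficiently close Cartan pairs of separable C*-algebras are isomorphic, with a universal tolerance and no amenability assumption. On a separable Hilbert space the isomorphism is implemented by a unitary which is close to the identity up to a factor from the von Neumann algebra generated by the Cartan subalgebra. The proof combines the recent perturbation theorem for von Neumann algebras with a method for turning bounded measurable primitives of a groupoid $2$-cocycle into continuous ones. We also show that close outer crossed products of a common simple C*-algebra by arbitrary discrete groups are small unitary perturbations of each other, by a unitary commuting with that algebra, when there is a trace. This can fail when there is none.
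\end{abstract}

\section{Introduction}

Kadison and Kastler \cite{KK} asked whether two operator algebras whose unit balls are uniformly close must be spatially isomorphic. For von Neumann algebras a recent preprint of OpenAI \cite{OAI1} gives a positive answer, with an implementing unitary close to the identity. C*-algebras behave differently. Choi and Christensen \cite{CC} found non-separable counterexamples, and Johnson \cite{Joh} showed that a small unitary cannot be expected even in the separable case. Christensen, Sinclair, Smith, White and Winter \cite{CSSWW} proved the conjecture for separable nuclear C*-algebras on separable Hilbert spaces, but it is false for separable C*-algebras in general \cite{OAI2}. This leaves the question of what structure can take the place of nuclearity.

One answer comes from intermediate subalgebras. Ino and Watatani \cite{IW} proved that close algebras $A$ and $B$ containing a common subalgebra $C$ of finite index are conjugate by a small unitary commuting with $C$, and Dickson \cite{Dic} made the constants universal. Ino \cite{Ino} obtained conjugacy results when $A$ is a crossed product of $C$ by an amenable group. In each case $A$ is amenable relative to $C$, and there is a conditional expectation onto $B$ from an algebra containing $A$. For II$_1$ factors, Cameron et al.\ \cite{CCSSWW} went beyond amenability by using Cartan subalgebras. They showed that a factor close to a group measure space factor is a twisted version of it, and removed the twist under hypotheses on the bounded cohomology of the group.

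Our main result (Theorem \ref{main}) establishes the conjecture for all separable Cartan pairs. Suppose that $C$ is a Cartan subalgebra of $A$, that $D$ is a regular abelian subalgebra of $B$, and that $d(A,B)$ and $d(C,D)$ are below a universal constant. Then there is an isomorphism of $A$ onto $B$ which carries $C$ onto $D$. On a separable Hilbert space it is implemented by a unitary $vw$, where $w$ is close to the identity and $v\in D''$. If $C=D$, this unitary commutes with $C$. There is no assumption of nuclearity, exactness, finite index or vanishing of cohomology, and no expectation onto $B$ is needed. For instance, $A$ can be $C(X)\rtimes_r\Gamma$ for any topologically free action of any countable group on a compact metric space. This is a theorem about pairs: it makes no assertion about neighbours of $A$ which have no regular abelian subalgebra close to $C$.

By the work of Kumjian \cite{Kum} and Renault \cite{Ren}, a Cartan pair is described by an \'etale groupoid and a twist. Following the strategy of \cite{CCSSWW}, we show that close pairs have the same groupoid and that their twists differ by a small continuous real $2$-cocycle. The difficulty is to trivialise this cocycle, since small cocycles need not be coboundaries. We use the theorem of \cite{OAI1}, on which both of our positive perturbation theorems depend, to obtain a bounded measurable primitive for each quasi-invariant measure. We then prove that on any second countable Hausdorff \'etale groupoid this forces the existence of a continuous primitive (Theorem \ref{primitive}). That argument is an abelian counterpart of the intertwining in \cite{CSSWW}. The averaging for which nuclearity is used there is replaced by a supremum, and this is why amenability plays no role.

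Commutativity of $C$ matters. When $C$ is simple and $A$ and $B$ are outer crossed products of $C$ by arbitrary discrete groups, we recover the conclusion of Ino, Watatani and Dickson provided that $A$ has a tracial state (Theorem \ref{tracial}). Without a trace the conclusion is false: the Euler class of a surface group gives a continuous path of such crossed products, no two of which are isomorphic over $C$ (Theorem \ref{example}).

Section 2 contains the results on cocycles and does not involve operator algebras. Section 3 treats Cartan pairs, and Section 4 treats crossed products of simple C*-algebras.

\section{Bounded Cocycles and Continuous Primitives}

Let $G$ be a second countable locally compact Hausdorff \'etale groupoid with unit space $X$, range and source maps $r$ and $s$, and set of composable pairs $G^{(2)}$. Write $G_x=s^{-1}(x)$, $G^x=r^{-1}(x)$ and $G_x^x=G_x\cap G^x$. For invariant $Y\subseteq X$ write $G|_Y=s^{-1}(Y)$. A measure on $X$ is \emph{quasi-invariant} if the saturation of every null Borel set is null. Summing translates along countably many bisections shows that every finite measure on $X$ is absolutely continuous with respect to a quasi-invariant probability measure.

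For real functions $f$ on $G$ and $k$ on $X$ put
\begin{equation}
\partial f(g,h)=f(g)+f(h)-f(gh),\qquad dk(g)=k(r(g))-k(s(g)),
\end{equation}
so that $\partial dk=0$. We call $f$ a \emph{primitive} of $\partial f$.

\begin{defn}
A continuous function $c:G^{(2)}\to\mathbb R$ has \emph{measurable primitives bounded by $R$} if, for every quasi-invariant probability measure on $X$, there are an invariant conull Borel set $Y$ and a Borel function $f:G|_Y\to[-R,R]$ with $\partial f=c$ on $(G|_Y)^{(2)}$.
\end{defn}

The theorem below produces a continuous primitive, which is not claimed to be bounded. Its second part will be used to control the isomorphisms in Section 3.

\begin{thm}\label{primitive}
If $c$ has measurable primitives bounded by $R$, then $c$ has a continuous primitive. More precisely, for any probability measure $\mu$ on $X$ there are continuous functions $f_n:G\to[-R,R]$ and non-negative functions $k_n\in C_c(X)$ such that
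\begin{enumerate}
\item $\partial f_n\to c$ uniformly on compact sets;
\item $\sum_nk_n$ converges $\mu$-almost everywhere;
\item $\sum_n|f_{n+1}-f_n-dk_n|$ converges uniformly on compact sets.
\end{enumerate}
For each $N$ the function
\begin{equation}\label{FN}
F_N=\lim_{n\to\infty}\big(f_n-d(k_N+\dots+k_{n-1})\big)
\end{equation}
is then a continuous primitive of $c$. The limit in \eqref{FN} is uniform on compact sets, and $F_N-f_N\to0$ uniformly on compact sets.
\end{thm}

We begin by finding approximate primitives.

\begin{lem}\label{HB}
Suppose that $c$ has measurable primitives bounded by $R$. For every compact $K\subseteq G^{(2)}$ and $\eta>0$ there is a continuous $f:G\to[-R,R]$ with $|\partial f-c|<\eta$ on $K$.
\end{lem}

\begin{proof}
If not, the Hahn-Banach theorem gives a finite signed measure $\kappa$ on $K$ with
\begin{equation}\label{separate}
\int c\,d\kappa>\sup\Big\{\int\partial f\,d\kappa\ :\ f:G\to[-R,R]\text{ continuous}\Big\}.
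\end{equation}
Choose a quasi-invariant probability measure dominating the image of $|\kappa|$ under $(g,h)\mapsto s(h)$. Let $f$ be a corresponding Borel primitive, extended by zero to $G$, so that $\partial f=c$ holds $|\kappa|$-almost everywhere. Let $\kappa'$ be the sum of the images of $|\kappa|$ under the maps sending $(g,h)$ to $g$, $h$ and $gh$. By Lusin's theorem, $f$ is the $\kappa'$-almost everywhere limit of continuous functions $f_n:G\to[-R,R]$. Dominated convergence gives $\int\partial f_n\,d\kappa\to\int c\,d\kappa$, contradicting \eqref{separate}.
\end{proof}

The difference of two approximate primitives is a bounded approximate $1$-cocycle. A bounded $1$-cocycle is the coboundary of its fibrewise supremum, an observation familiar from the Gottschalk-Hedlund theorem (see \cite{Ren2} for that theorem on groupoids). We truncate this supremum so that it is continuous and tolerates errors.

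\begin{lem}\label{sup}
Let $K\subseteq G$ be compact and $R,\eta>0$. There is a compact $K'\subseteq G$ with the following property. If $\phi:G\to[-R,R]$ satisfies $|\partial\phi|\leq\eta/6$ on $(K'\times K')\cap G^{(2)}$, then there is $k:X\to[0,R]$ with
\begin{equation}\label{supest}
|\phi-dk|\leq\eta\ \text{ on }K,\qquad k(x)\leq\sum_{h\in K'\cap G^x}|\phi(h)|\quad(x\in X).
\end{equation}
If $\phi$ is continuous, then $k$ can be taken in $C_c(X)$.
\end{lem}

\begin{proof}
Enlarge $K$ so that $K=K^{-1}$ and $r(K)\subseteq K$, and fix $N$ with $R/N\leq\eta/2$. Choose $\psi_1,\dots,\psi_N\in C_c(G)$ with values in $[0,1]$, all equal to $1$ on $K$, such that $\psi_{j+1}=1$ on $K\cdot\supp\psi_j$. Put $\psi=N^{-1}\sum_j\psi_j$ and $K'=\supp\psi$. For composable $g\in K$ and $h\in G$ we have $\psi_{j+1}(gh)\geq\psi_j(h)$, and hence
\begin{equation}\label{slow}
\psi(gh)\geq\psi(h)-1/N.
\end{equation}
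Define
\begin{equation}
\Phi=\max\{0,\ \phi-R(1-\psi)\},\qquad k(x)=\max_{h\in G^x}\Phi(h).
\end{equation}
The function $\Phi$ is supported in $K'$, which meets each $G^x$ in a finite set, and $0\leq\Phi\leq|\phi|$. This gives the upper bounds on $k$. Since $r$ is a local homeomorphism and $K'$ is compact, $k$ is locally a maximum of finitely many continuous functions when $\phi$ is continuous. It vanishes outside $r(K')$.

Let $g\in K$. If $k(s(g))=0$, then $dk(g)\geq\Phi(g)\geq\phi(g)$. Otherwise $k(s(g))=\phi(h)-R(1-\psi(h))$ for some $h\in K'\cap G^{s(g)}$, and \eqref{slow} gives
\begin{equation}
k(r(g))\geq\phi(gh)-R(1-\psi(gh))\geq\phi(g)+k(s(g))-\eta/6-R/N.
\end{equation}
In both cases $dk(g)\geq\phi(g)-2\eta/3$. Now
\begin{equation}
|\phi(g)+\phi(g^{-1})|=|\partial\phi(g,g^{-1})+\partial\phi(r(g),r(g))|\leq\eta/3,
\end{equation}
so the same inequality for $g^{-1}$ yields $dk(g)\leq\phi(g)+\eta$.
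\end{proof}

\begin{proof}[Proof of Theorem \ref{primitive}]
Let $\nu$ be the measure on $G$ given by $\nu(S)=\int\#(S\cap G^x)\,d\mu(x)$. It is finite on compact sets. Lemma \ref{HB} provides continuous $f_n:G\to[-R,R]$ satisfying condition 1. This condition survives passing to subsequences and to convex combinations of tails. By weak compactness and Mazur's theorem in the $L^2$-space of a finite measure equivalent to $\nu$, we may therefore assume that $(f_n)$ converges $\nu$-almost everywhere.

Let $(K_n)$ be an increasing sequence of compact sets whose interiors cover $G$. Let $K_n'$ be given by Lemma \ref{sup} for the set $K_n$, the bound $2R$ and the tolerance $2^{-n}$. Passing to a subsequence, we can arrange that
\begin{equation}
|\partial(f_{n+1}-f_n)|\leq2^{-n}/6\ \text{ on }(K_n'\times K_n')\cap G^{(2)},\qquad\int_{K_n'}|f_{n+1}-f_n|\,d\nu\leq2^{-n}.
\end{equation}
Apply Lemma \ref{sup} to $f_{n+1}-f_n$ to obtain $k_n$. The first estimate in \eqref{supest} gives condition 3. The second gives $\int k_n\,d\mu\leq2^{-n}$, and hence condition 2. Finally
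\begin{equation}
F_N=f_N+\sum_{n\geq N}(f_{n+1}-f_n-dk_n),
\end{equation}
so the assertions about convergence follow from condition 3, and $\partial F_N=\lim_n\partial f_n=c$.
\end{proof}

Our measurable primitives will come from projective representations with an almost invariant vector. The next lemma uses two standard devices from the theory of property (T): passing to Hilbert-Schmidt operators (compare \cite{NPS}) and taking circumcentres fibrewise (compare \cite[Section 3]{AD2}).

\begin{lem}\label{line}
Let $\mathcal G$ be any groupoid. Suppose given Hilbert spaces $\mathcal K_x$ with unit vectors $\omega_x$, indexed by the units of $\mathcal G$, and unitaries $W_g:\mathcal K_{s(g)}\to\mathcal K_{r(g)}$ such that
\begin{equation}
W_gW_h\in\mathbb TW_{gh},\qquad\|W_g\omega_{s(g)}-\omega_{r(g)}\|\leq\kappa\leq1/100.
\end{equation}
Then there are unit vectors $\omega'_x\in\mathcal K_x$ and a function $f:\mathcal G\to[-10\kappa,10\kappa]$ with
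\begin{equation}\label{eigen}
W_g\omega'_{s(g)}=e^{-if(g)}\omega'_{r(g)}.
\end{equation}
If $\mathcal G=G|_Y$ for an invariant Borel set $Y$, and the data form Borel fields on separable Hilbert spaces, then $f$ is Borel.
\end{lem}

\begin{proof}
Let $q_x$ be the projection onto $\mathbb C\omega_x$. Let $Q_x$ be the circumcentre of
\begin{equation}
\Omega_x=\{W_gq_{s(g)}W_g^*:r(g)=x\}
\end{equation}
in the Hilbert-Schmidt operators on $\mathcal K_x$. Conjugation by $W_g$ maps $\Omega_{s(g)}$ onto $\Omega_{r(g)}$, so it maps $Q_{s(g)}$ to $Q_{r(g)}$. The circumcentre lies in the closed convex hull of $\Omega_x$, so $Q_x$ is positive and $\|Q_x-q_x\|\leq\kappa$ in operator norm. Its spectral projection $q'_x$ for $[1/2,1]$ thus satisfies $\|q_x'-q_x\|\leq2\kappa$, and has rank one. Put $\omega_x'=q_x'\omega_x/\|q_x'\omega_x\|$, so that $\|\omega'_x-\omega_x\|\leq4\kappa$. Then $W_g\omega'_{s(g)}$ is a multiple of $\omega'_{r(g)}$ by a unimodular scalar within $9\kappa$ of $1$. This defines $f$.

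In the Borel case the sets $\Omega_x$ are enumerated by countably many Borel sections. The circumcentre is the limit of any minimising sequence for the function $Q\mapsto\sup_{q\in\Omega_x}\|Q-q\|_2$, and such a sequence can be selected in a Borel way from a countable dense family of sections. Hence $Q_x$, $\omega_x'$ and $f$ are Borel.
\end{proof}

\section{Perturbations of Cartan Pairs}

We first recall the definitions and the results that we need.

\begin{defn}
For C*-subalgebras $A$ and $B$ of a C*-algebra, $d(A,B)$ is the Hausdorff distance between their closed unit balls $A_1$ and $B_1$.

A \emph{normaliser} of a C*-subalgebra $C\subseteq A$ is an element $n\in A$ with $nCn^*\cup n^*Cn\subseteq C$. We call $C$ \emph{regular} if it contains an approximate unit for $A$ and its normalisers span a dense subspace of $A$. A \emph{Cartan subalgebra} is a regular maximal abelian subalgebra which is the range of a faithful conditional expectation.
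\end{defn}

The following facts are from \cite[Sections 4 and 5]{Ren}. If $C=C_0(X)$ is regular and abelian, a normaliser $n$ has $n^*n\in C$ and determines a homeomorphism $\sigma_n$ from $\dom n=\{x:n^*n(x)>0\}$ onto an open subset of $X$, by
\begin{equation}\label{weyl}
n^*zn=(z\circ\sigma_n)\,n^*n,\qquad z\in C.
\end{equation}
Suppose that $A$ is separable and $C$ is Cartan. The germs of the maps $\sigma_n$ form a second countable locally compact Hausdorff \'etale groupoid $G_A$, in which the units with trivial isotropy are dense. There is a Fell line bundle $L_A$ over $G_A$ such that $A=C_r^*(G_A,L_A)$. This is the completion of the convolution algebra $C_c(G_A,L_A)$ in the regular representations on the spaces $\ell^2((G_A)_x,L_A)$. Each $a\in A$ is a continuous section $g\mapsto a(g)$ vanishing at infinity, and the expectation $E_A$ is restriction to $X$. The regular representation at $x$ is the GNS representation of $a\mapsto E_A(a)(x)$. A compactly supported section carried by a bisection is a normaliser, and its norm is its supremum norm. For any compactly supported $a$, the Schur test bounds $\|a\|$ by
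\begin{equation}
\|a\|_I=\sup_{x\in X}\max\Big\{\sum_{s(g)=x}|a(g)|,\ \sum_{r(g)=x}|a(g)|\Big\}.
\end{equation}

We use three perturbation theorems for von Neumann algebras.

\begin{thm}\label{known}
Let $M$ and $N$ be von Neumann algebras containing the identity of an arbitrary Hilbert space.
\begin{enumerate}
\item \textup{(OpenAI \cite[Theorem 1.1]{OAI1}.)} For every $\epsilon>0$ there is $\delta>0$, depending only on $\epsilon$, such that $d(M,N)<\delta$ implies $uMu^*=N$ for a unitary $u$ with $\|u-1\|<\epsilon$.
\item \textup{(Christensen \cite{Chr80}; see \cite[Theorem 3.3]{CCSSWW}.)} If $M$ is injective and $d(M,N)<\delta<1/101$, then $uMu^*=N$ for a unitary $u\in(M\cup N)''$ with $\|u-1\|\leq150\delta$.
\item \textup{(Kadison and Ringrose \cite[Lemma 5 and Theorem 7]{KR}.)} An automorphism $\beta$ of $M$ with $\|\beta-\mathrm{id}\|<2$ is implemented by a unitary $u\in M$ with $\|u-1\|\leq\|\beta-\mathrm{id}\|$.
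\end{enumerate}
\end{thm}

Part 1 also holds for weakly closed *-algebras whose units $e_M$ and $e_N$ are not the identity. Indeed $d(M,N)<\delta$ gives $\|(1-e_N)e_M\|<\delta$ and $\|(1-e_M)e_N\|<\delta$, so a unitary close to $1$ makes the units equal. We will also use that taking weak closures does not increase $d$, by Kaplansky's density theorem.

\begin{lem}\label{bidual}
For every $\gamma>0$ there is $\delta>0$ such that, whenever $d(A,B)<\delta$, there is a *-isomorphism $\theta:A^{**}\to B^{**}$ with $\|\theta(x)-x\|\leq\gamma\|x\|$ in $C^*(A,B)^{**}$. If $C\subseteq A$ and $D\subseteq B$ are regular abelian subalgebras with $d(C,D)<\delta$, then we can take $\theta(C)=D$, and $\theta|_C=\mathrm{id}$ when $C=D$.
\end{lem}

\begin{proof}
We may assume that $\gamma,\delta<1/4$. For the first statement apply part 1 of Theorem \ref{known} in the universal representation of $C^*(A,B)$. The algebras $\theta(C^{**})$ and $D^{**}$ are then close abelian von Neumann subalgebras of $B^{**}$ containing its unit. After decreasing $\delta$, part 2 lets us adjust $\theta$ so that they are equal.

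Now $\theta(C)$ and $D$ generate a commutative C*-algebra, and $d(\theta(C),D)<1/2$. Distinct *-homomorphisms from a commutative C*-algebra to $\mathbb C$, including zero, are at distance at least $1$. So two such homomorphisms on the generated algebra agree on $D$ if and only if they agree on $\theta(C)$. The Stone-Weierstrass theorem gives $\theta(C)=D$. If $C=D$, the same fact gives $\chi\circ\theta=\chi$ for each character $\chi$ of $C$.
\end{proof}

\begin{lem}\label{implement}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $A,B\subseteq\BH$ satisfy $d(A,B)<\delta$, and let $\beta$ be a *-homomorphism from $A$ into the weak closure $N$ of $B$ with $\|\beta(a)-a\|\leq\delta\|a\|$. Then $\beta=\Ad(w)$ for a unitary $w$ with $\|w-1\|<\epsilon$.
\end{lem}

\begin{proof}
By part 1 of Theorem \ref{known} it suffices to treat the case that $N$ is also the weak closure of $A$ and $\delta<\min\{1,\epsilon\}$. Let $\bar\beta,\bar\iota:A^{**}\to N$ be the normal extensions of $\beta$ and the inclusion, so that $\|\bar\beta-\bar\iota\|\leq\delta$. The central projection generating $\ker\bar\iota$ is mapped by $\bar\beta$ to a projection of norm less than one, hence to zero. Thus $\bar\beta=\beta_1\circ\bar\iota$ for a *-homomorphism $\beta_1:N\to N$ with $\|\beta_1-\mathrm{id}\|\leq\delta$. This map is invertible, and part 3 of Theorem \ref{known} applies.
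\end{proof}

Lemma \ref{bidual} allows us to replace $A$ by $\theta(A)$. In the next four lemmas we therefore work under the following assumption.

\begin{quote}
$(*)$\quad $B$ is a separable C*-algebra, $A\subseteq B^{**}$ is a separable weakly dense C*-subalgebra, and $d(A,B)<\gamma\leq10^{-3}$. The algebra $C=C_0(X)\subseteq A\cap B$ is Cartan in $A$ and regular in $B$.
\end{quote}

For $x\in X$ let $p_x\in C^{**}$ be the characteristic function of $\{x\}$. Let $X_0$ be the dense invariant set of points with trivial isotropy in $G_A$, and fix $x\in X_0$. If $a\in C_c(G_A,L_A)$ is carried by a bisection, then $\|zaz-a(x)z^2\|\to0$ as $z$ runs through positive contractions in $C$ with $z(x)=1$ and supports shrinking to $x$. Hence $p_xap_x=E_A(a)(x)p_x$ for all $a\in A$. By weak density there is a normal state $e_x$ on $B^{**}$ with
\begin{equation}
p_xmp_x=e_x(m)p_x,\qquad m\in B^{**}.
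\end{equation}
Its GNS representation $\pi_x$ restricts to the regular representation of $A$ at $x$. In particular the projections $\pi_x(p_y)$, for $y$ in the orbit of $x$, have rank one and sum to the identity. Put $\pi=\bigoplus_{x\in X_0}\pi_x$. As $X_0$ is dense and $E_A$ is faithful, $\pi$ is faithful on $A$. Approximating by elements of $A$ gives $\|\pi(b)\|\geq(1-2\gamma)\|b\|$ for $b\in B$, so $\pi$ is faithful, hence isometric, on $B$ as well.

\begin{lem}\label{cartan}
Assume $(*)$. Then $C$ is Cartan in $B$, and its expectation satisfies $E_B(b)(x)=e_x(b)$ for $x\in X_0$.
\end{lem}

\begin{proof}
Let $b\in C'\cap B$ be a contraction and choose $a\in A$ with $\|a-b\|<\gamma$. The operator $\pi(b-E_A(a))$ is diagonal with entries $e_y(b-a)$, so $\|b-E_A(a)\|\leq\gamma$. By Riesz's lemma, $C'\cap B=C$.

Let $m\in B$ be a normaliser and $y\in X_0\cap\dom m$. By \eqref{weyl} we have $mp_y=p_{\sigma_m(y)}mp_y$. So $e_y(m)=0$ if $\sigma_m(y)\neq y$, and $|e_y(m)|^2=m^*m(y)$ otherwise. Given $x\in\dom m$, choose $z\in C$ such that $m'=mz$ is a contraction with $m'^*m'=1$ near $x$, and choose $a\in A$ with $\|a-m'\|<\gamma$. For $y\in X_0$ near $x$, the number $|e_y(m')|$ is $0$ or $1$, and is within $\gamma$ of the continuous function $|E_A(a)|$. It is therefore constant near $x$.

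Since $X_0$ is dense, it follows that $\dom m$ is the disjoint union of open sets $U$ and $U'$ such that $\sigma_m$ is the identity on $U$ and $e_y(m)=0$ for $y\in U'\cap X_0$. The functions $z_j=1_U(m^*m)^{1/j}$ lie in $C$, and $mz_j$ converges in norm to some $m_0\in B$. By \eqref{weyl}, $m_0$ commutes with $C$, so $m_0\in C$. By construction $e_y(m)=m_0(y)$ for all $y\in X_0$.

Regularity now shows that, for each $b\in B$, the function $y\mapsto e_y(b)$ on $X_0$ extends to an element $E_B(b)$ of $C$. This defines a conditional expectation. If $E_B(b^*b)=0$, then $bp_y=0$ for all $y\in X_0$, so $\pi(b)=0$ and $b=0$.
\end{proof}

We can thus write $B=C_r^*(G_B,L_B)$, and $\pi_x$ restricts to the regular representation of $B$ at $x\in X_0$. Since the projections $\pi_x(p_y)$ have rank at most one, points of $X_0$ have trivial isotropy in $G_B$, and
\begin{equation}\label{entry}
|b(g)|=\|p_{r(g)}bp_{s(g)}\|,\qquad b\in B,\ g\in G_B|_{X_0}.
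\end{equation}
The same formula holds for $A$.

To compare the two line bundles, including at points with isotropy, let $P=C^*(A,B)\subseteq B^{**}$. For $\xi$ in the fibre of $L_A$ over $g$, define
\begin{equation}
j_A(\xi)=np_{s(g)}\in P^{**},
\end{equation}
where $n\in C_c(G_A,L_A)$ is carried by an open bisection containing $g$ and $n(g)=\xi$. If $n'$ is another choice, then $\|(n-n')z\|\to0$ as the support of the contraction $z\in C$ shrinks to $s(g)$, so $j_A(\xi)$ is well defined. The map $j_A$ is linear and isometric on fibres, preserves adjoints, and satisfies $j_A(\xi)j_A(\xi')=j_A(\xi\xi')$ for composable elements. Define $j_B$ in the same way.

\begin{lem}\label{groupoid}
Assume $(*)$. The groupoids of germs $G_A$ and $G_B$ coincide, and there is a continuous unitary isomorphism of line bundles $T:L_A\to L_B$ with
\begin{equation}\label{close}
\|j_A(\xi)-j_B(T\xi)\|\leq6\gamma|\xi|,\qquad\xi\in L_A.
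\end{equation}
\end{lem}

\begin{proof}
Let $n\in C_c(G_A,L_A)$ be a contraction carried by a bisection, with $|n|=1$ on an open set $U$. Such sets $U$ cover $G_A$. Put $V=s(U)$, choose $b\in B_1$ with $\|n-b\|<\gamma$, and consider the open set
\begin{equation}
O=\{g\in G_B:s(g)\in V,\ |b(g)|>1/2\}.
\end{equation}
For $x\in V\cap X_0$, the norm $\|p_ynp_x\|$ is $1$ if $y=\sigma_n(x)$ and $0$ otherwise. By \eqref{entry}, one element $g\in(G_B)_x$ has $|b(g)|\geq1-\gamma$, its range is $\sigma_n(x)$, and all others have $|b(g)|\leq\gamma$. By density and continuity, $|b|$ takes no value in $(\gamma,1-\gamma)$ on $s^{-1}(V)$. As $\sum_{s(g)=x}|b(g)|^2\leq1$ for every $x$, the map $s$ is injective on $O$. The set $\{|b|\geq1/2\}$ is compact, so $s(O)$ is closed in $V$. It is also dense, so $s(O)=V$. By continuity, $O$ is a bisection inducing $\sigma_n|_V$.

Thus the germs in $U$ belong to $G_B$, and this identifies $U$ homeomorphically with $O$. Interchanging $A$ and $B$ in this argument shows that $G_A=G_B$ as topological groupoids.

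Let $z\in C_c(V)$ be a positive contraction, and let $m\in C_c(G_B,L_B)$ agree with $bz$ on $O$ and vanish elsewhere. The only non-zero matrix entries of $\pi(nz-m)$ are given by $z(x)p_{\sigma_n(x)}(n-b)p_x$ for $x\in V\cap X_0$. There is at most one in each row and column, so $\|\pi(nz-m)\|\leq\gamma$. Since $\pi$ is isometric on $B$, we get $\|bz-m\|\leq2\gamma$, and so $\|nz-m\|\leq3\gamma$. Taking $z(s(g))=1$ gives
\begin{equation}
\|j_A(n(g))-j_B(b(g))\|\leq3\gamma,\qquad g\in U.
\end{equation}
So $n(g)\mapsto b(g)$ defines a continuous bundle map over $U$ satisfying \eqref{close} with constant $3\gamma$. A partition of unity gives a global bundle map with the same bound. Its norm on each fibre is within $3\gamma$ of $1$, and we obtain $T$ by normalising.
\end{proof}

From now on write $G=G_A=G_B$ and $R=60\gamma$. For $\xi$ and $\xi'$ over composable elements $g$ and $h$ we have
\begin{equation}\label{cocycle}
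(T\xi)(T\xi')=e^{ic(g,h)}\,T(\xi\xi'),
\end{equation}
where $|e^{ic(g,h)}-1|\leq18\gamma$ by \eqref{close}. This determines a continuous function $c:G^{(2)}\to[-20\gamma,20\gamma]$. If $f$ is a continuous real function on $G$ and $a\in C_c(G,L_A)$, define $a_f\in C_c(G,L_B)$ by
\begin{equation}
a_f(g)=e^{-if(g)}\,Ta(g).
\end{equation}
When $\partial f=c$, the unitary bundle map $e^{-if}T$ is multiplicative, and so preserves units and adjoints. In that case $a\mapsto a_f$ extends to a *-isomorphism of $A$ onto $B$ which is the identity on $C$.

The next lemma is where we use that $A$ lies in $B^{**}$, so that it acts in every representation of $B$ and commutes with the commutant of $B$.

\begin{lem}\label{measurable}
Assume $(*)$. Then $c$ has measurable primitives bounded by $R$.
\end{lem}

\begin{proof}
Let $\mu$ be a quasi-invariant probability measure, and let $\lambda_x$ be the regular representation of $B$ on $\ell^2(G_x,L_B)$. The representation $\lambda=\int^\oplus\lambda_x\,d\mu(x)$ extends normally to $B^{**}$, with range $\lambda(B)''$ consisting of decomposable operators. Since $P$ is separable, we can write $\lambda|_P=\int^\oplus\rho_x\,d\mu(x)$ for a Borel field of representations $\rho_x$ of $P$ \cite[Lemma 8.3.1]{Dix}, and $\rho_x|_B=\lambda_x$ almost everywhere.

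For a unit vector $\zeta\in L_B$ over $g$, let $S_\zeta:\ell^2(G_{s(g)},L_B)\to\ell^2(G_{r(g)},L_B)$ be the unitary of right multiplication by $\zeta^*$. It intertwines $\lambda_{s(g)}$ and $\lambda_{r(g)}$, and $S_\zeta S_{\zeta'}=S_{\zeta\zeta'}$. Take a Borel section of unit vectors over a bisection. By quasi-invariance, the corresponding operators $S_\zeta$, weighted by the square root of the Radon-Nikodym derivative, assemble to a partial isometry on the direct integral. It commutes with $\lambda(B)$, and hence with $\lambda(P)$. As $P$ is separable and countably many bisections cover $G$, there is an invariant conull Borel set $Y$ such that $\rho_x|_B=\lambda_x$ for $x\in Y$ and
\begin{equation}\label{equivariant}
S_\zeta\,\rho_{s(g)}(y)=\rho_{r(g)}(y)\,S_\zeta,\qquad y\in P,\ g\in G|_Y.
\end{equation}
Extend each $\rho_x$ normally to $P^{**}$. Then \eqref{equivariant} holds for $y\in P^{**}$.

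For $x\in Y$ let $\mathcal K_x=\ell^2(G_x^x,L_B)$, which is the range of $\rho_x(p_x)$, and let $\omega_x\in\mathcal K_x$ be the canonical unit vector supported at $x$. For $g\in G|_Y$ take a unit vector $\xi\in L_A$ over $g$ and put
\begin{equation}
W_g=S_{T\xi}\,\rho_{s(g)}(j_A(\xi))\big|_{\mathcal K_{s(g)}}.
\end{equation}
This is a unitary onto $\mathcal K_{r(g)}$ which does not depend on $\xi$. It is Borel in $g$, because locally it has the form $S_{Tn(g)}\rho_{s(g)}(n)|_{\mathcal K_{s(g)}}$ for a fixed normaliser $n$. Equations \eqref{cocycle} and \eqref{equivariant} give
\begin{equation}\label{projective}
W_gW_h=e^{-ic(g,h)}W_{gh}.
\end{equation}
Since $S_{T\xi}\rho_{s(g)}(j_B(T\xi))\omega_{s(g)}=\omega_{r(g)}$, the estimate \eqref{close} gives $\|W_g\omega_{s(g)}-\omega_{r(g)}\|\leq6\gamma$.

Lemma \ref{line} now provides a Borel function $f:G|_Y\to[-R,R]$ satisfying \eqref{eigen}. By \eqref{projective} we have $e^{i\partial f}=e^{ic}$. As $|\partial f-c|\leq200\gamma<2\pi$, it follows that $\partial f=c$.
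\end{proof}

Together with Theorem \ref{primitive}, this already shows that $A$ and $B$ are isomorphic over $C$. To implement the isomorphism we need to know that bounded approximate primitives move elements only a little in norm.

\begin{lem}\label{estimate}
Assume $(*)$. Let $f_n:G\to[-R,R]$ be continuous, with $\partial f_n\to c$ uniformly on compact sets. Then
\begin{equation}
\limsup_{n\to\infty}\|a_{f_n}-a\|\leq122\gamma\|a\|,\qquad a\in C_c(G,L_A).
\end{equation}
\end{lem}

\begin{proof}
For $g\in G|_{X_0}$ the space $p_{r(g)}B^{**}p_{s(g)}$ is one dimensional. By \eqref{close}, the images of $j_A(\xi)$ and $j_B(T\xi)$ in $B^{**}$ therefore satisfy $j_A(\xi)=e^{-if_0(g)}j_B(T\xi)$ for $\xi$ over $g$, where $|f_0(g)|\leq R$. Multiplicativity of $j_A$ and $j_B$ gives $\partial f_0=c$ over $X_0$. Let $\phi_n$ be $f_n-f_0$ on $G|_{X_0}$ and zero elsewhere. Then $|\phi_n|\leq2R$, the functions $\partial\phi_n$ tend to zero uniformly on compact sets, and
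\begin{equation}\label{schur}
p_{r(g)}a_{f_n}p_{s(g)}=e^{-i\phi_n(g)}\,p_{r(g)}ap_{s(g)},\qquad g\in G|_{X_0}.
\end{equation}
Fix $\eta>0$. For large $n$, Lemma \ref{sup} gives $k:X\to[0,2R]$ with $|\phi_n-dk|\leq\eta$ on $\supp a$. The diagonal unitary $Z=\sum_{y\in X_0}e^{i(R-k(y))}\pi(p_y)$ satisfies $\|Z-1\|\leq R$. By \eqref{schur} and the Schur test,
\begin{equation}
\|\pi(a_{f_n})-Z\pi(a)Z^*\|\leq\eta\|a\|_I.
\end{equation}
Hence $\limsup_n\|\pi(a_{f_n}-a)\|\leq2R\|a\|$. Choose $b\in B$ with $\|a-b\|\leq\gamma\|a\|$. Since $\pi$ is isometric on $B$, we have $\limsup_n\|a_{f_n}-b\|\leq(2R+\gamma)\|a\|$, and the result follows.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $A,B\subseteq\BH$ be separable C*-algebras, let $C$ be a Cartan subalgebra of $A$ and let $D$ be a regular abelian subalgebra of $B$. Suppose that $d(A,B)<\delta$ and $d(C,D)<\delta$. Then $D$ is Cartan in $B$, and for each finite set $\mathcal F\subseteq A_1$ there is a *-isomorphism $\alpha$ of $A$ onto $B$ such that
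\begin{enumerate}
\item $\alpha(C)=D$, and $\alpha|_C=\mathrm{id}$ if $C=D$;
\item $\|\alpha(a)-a\|<\epsilon$ for all $a\in\mathcal F\cup C_1$;
\item if $\mathcal H$ is separable, then $\alpha=\Ad(vw)$ for unitaries $v\in D''$ and $w\in\BH$ with $\|w-1\|<\epsilon$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $\gamma\leq10^{-3}$ such that $124\gamma$ is less than both $\epsilon$ and the tolerance which Lemma \ref{implement} gives for $\epsilon$. Let $\delta\leq\gamma/2$ be given by Lemma \ref{bidual} for $\gamma/2$, and let $\theta:A^{**}\to B^{**}$ be the resulting isomorphism, with $\theta(C)=D$. Then $\theta(A)$, $B$ and $D=C_0(X)$ satisfy $(*)$, so $D$ is Cartan by Lemma \ref{cartan}. We use the notation introduced above for this triple. Let $\mathcal A\subseteq A$ be the dense *-subalgebra of those $a$ for which $\theta(a)$ is compactly supported.

If $\mathcal H$ is separable, let $\mu$ be a probability measure on $X$ which dominates the spectral measure of $D\subseteq\BH$. Otherwise let $\mu$ be arbitrary. By Lemma \ref{measurable}, we may take $f_n$, $k_n$ and $F_N$ as in Theorem \ref{primitive}. Each $F_N$ is a continuous primitive of $c$, so
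\begin{equation}
\alpha_N(a)=\theta(a)_{F_N},\qquad a\in\mathcal A,
\end{equation}
extends to a *-isomorphism of $A$ onto $B$ which agrees with $\theta$ on $C$. Lemma \ref{estimate} gives
\begin{equation}\label{approx}
\limsup_{n\to\infty}\|\theta(a)_{f_n}-a\|\leq123\gamma\|a\|,\qquad a\in\mathcal A.
\end{equation}
Here the norm is that of $C^*(A,B)\subseteq\BH$. As $F_N-f_N\to0$ uniformly on compact sets, we obtain $\limsup_N\|\alpha_N(a)-a\|\leq123\gamma\|a\|$ for $a\in\mathcal A$, and by density for all $a\in A$. So $\alpha=\alpha_N$ satisfies conditions 1 and 2 for large $N$.

Fix such an $N$ and suppose that $\mathcal H$ is separable. Put $h_n=k_N+\dots+k_{n-1}\in D$. These functions converge $\mu$-almost everywhere, so the unitaries $e^{ih_n}$ converge *-strongly on $\mathcal H$ to a unitary $v\in D''$. For $a\in\mathcal A$, equation \eqref{FN} shows that
\begin{equation}
e^{ih_n}\,\theta(a)_{f_n}\,e^{-ih_n}=\theta(a)_{f_n-dh_n}\longrightarrow\alpha(a)
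\end{equation}
in norm. Therefore $\theta(a)_{f_n}$ converges strongly to $\beta(a):=v^*\alpha(a)v$. The map $\beta$ is a *-homomorphism from $A$ into the weak closure of $B$, and $\|\beta(a)-a\|\leq123\gamma\|a\|$ by \eqref{approx}. By Lemma \ref{implement}, $\beta=\Ad(w)$ with $\|w-1\|<\epsilon$. This proves condition 3.
\end{proof}

\begin{rem}
Let a countable group $\Gamma$ act topologically freely on a compact metric space $X$. Then $C(X)$ is Cartan in $A=C(X)\rtimes_r\Gamma$. In any faithful representation on a separable Hilbert space, Theorem \ref{main} shows that each sufficiently close separable algebra containing $C(X)$ as a regular subalgebra is $uAu^*$ for a unitary $u$ commuting with $C(X)$. If $\Gamma$ is non-amenable and preserves a probability measure, then $A$ is not nuclear. Taking $A=B$ in the theorem shows that sufficiently close Cartan subalgebras of any separable C*-algebra are conjugate by an automorphism. We have not determined whether the factor $v$ in condition 3 can be removed.
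\end{rem}

\section{Crossed Products of Simple C*-algebras}

We now replace the abelian subalgebra by a simple one.

\begin{defn}
Let $C$ be a simple unital C*-algebra. A unital inclusion $C\subseteq A$ is an \emph{outer crossed product} if there are a discrete group $\Gamma$ and unitary normalisers $(u_g)_{g\in\Gamma}$ of $C$ in $A$ such that
\begin{itemize}
\item $u_1=1$, $u_gu_h\in Cu_{gh}$, and the spaces $Cu_g$ span a dense subspace of $A$;
\item $\Ad(u_g)|_C$ is outer for $g\neq1$;
\item there is a faithful conditional expectation $E_A:A\to C$ with $E_A(u_g)=0$ for $g\neq1$.
\end{itemize}
Write $\mathcal N_A$ for the group of all unitary normalisers of $C$ in $A$.
\end{defn}

These are the reduced twisted crossed products by outer twisted actions. They satisfy $C'\cap A=\mathbb C1$: a non-zero Fourier coefficient $E_A(au_g^*)$ of an element $a\in C'\cap A$ is a multiple of a unitary, and would make $\Ad(u_g)|_C$ inner.

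We use Kishimoto's lemma \cite[Lemma 3.2]{Kis} in the following form. If $C$ is simple, $\beta_1,\dots,\beta_n$ are outer automorphisms, $b_1,\dots,b_n\in C$ and $\eta>0$, then there is a positive $x\in C$ of norm one with $\|xb_j\beta_j(x)\|<\eta$ for all $j$.

\begin{lem}\label{normaliser}
Let $C\subseteq A$ and $C\subseteq B$ be outer crossed products with $d(A,B)<\delta<1$. For every $u\in\mathcal N_A$ there is $u'\in\mathcal N_B$ with $\Ad(u')|_C=\Ad(u)|_C$ and $\|u-u'\|\leq2\delta$.
\end{lem}

\begin{proof}
Let $(v_h)$ be the given normalisers in $B$, and choose a finite sum $b=\sum_hb_hv_h$ with $\|u-b\|<\delta$. If every $\Ad(v_hu^*)|_C$ were outer, Kishimoto's lemma would give a positive $x\in C$ of norm one with $\|xbu^*x\|<1-\delta$. This is impossible, as $\|xbu^*x-x^2\|<\delta$. So some $v\in\mathcal N_B$ induces the same automorphism of $C$ as $u$.

The unitary $y=uv^*$ commutes with $C$. Choose a finite Fourier sum $b'\in B$ with $\|y-b'\|<\delta$. Applying Kishimoto's lemma to the coefficients of $b'-E_B(b')$, we find a positive $x\in C$ of norm one with
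\begin{equation}
\|yx^2-xE_B(b')x\|<\delta.
\end{equation}
As $C$ is simple, $C^*(C,y)\cong C\otimes C(\operatorname{Sp}y)$. Thus $\|\lambda x^2-xE_B(b')x\|<\delta$ for every $\lambda\in\operatorname{Sp}y$, and the spectrum of $y$ has diameter at most $2\delta$. Take $u'=\lambda v$ for any such $\lambda$.
\end{proof}

The next theorem is an infinite index version of the results of \cite{IW,Dic}. It needs no separability and no condition on the groups.

\begin{thm}\label{tracial}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $C\subseteq A$ and $C\subseteq B$ be outer crossed products in $\BH$ with $d(A,B)<\delta$, and suppose that $A$ has a tracial state. Then $wAw^*=B$ for a unitary $w\in C'$ with $\|w-1\|<\epsilon$.
\end{thm}

\begin{proof}
Fix $\kappa\leq1/100$ such that $46\kappa$ is less than the tolerance which Lemma \ref{implement} gives for $\epsilon$. Take $\delta\leq\kappa/4$ and $\theta:A^{**}\to B^{**}$ from Lemma \ref{bidual}, applied with $\kappa/2$. A tracial state on $A$ extends to $A^{**}$, and so gives a tracial state $\tau_0$ on $B$. Since $C$ is simple, $\tau=\tau_0\circ E_B$ is a faithful trace on $B$. Regard $B$ as a subalgebra of $N=\pi_\tau(B)''$, and let $\rho:A\to N$ be $\theta$ followed by the normal map $B^{**}\to N$.

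For $u\in\mathcal N_A$ choose $u'$ as in Lemma \ref{normaliser}, so that $\|\rho(u)-u'\|\leq\kappa$. Since $C'\cap B=\mathbb C1$, we have $(u_1u_2)'\in\mathbb Tu_1'u_2'$. Apply Lemma \ref{line} to the group $\mathcal N_A$, the unitaries $\xi\mapsto\rho(u)\xi u'^*$ on $L^2(N,\tau)$ and the vector $1$. It gives a unit vector $\omega'$ and elements $\chi(u)=e^{-if(u)}u'\in\mathcal N_B$ with
\begin{equation}
\rho(u)\omega'=\omega'\chi(u),\qquad|f(u)|\leq10\kappa.
\end{equation}
The unitaries $\chi(u_1u_2)$ and $\chi(u_1)\chi(u_2)$ are proportional and have the same right action on $\omega'$. So $\chi$ is a homomorphism, and $\|\chi(u)-\rho(u)\|\leq11\kappa$.

We now average as in \cite{Chr77}. Let $y$ be the element of least $2$-norm in the weakly closed convex hull of $\{\chi(u)\rho(u)^*:u\in\mathcal N_A\}$. By uniqueness $\chi(u)y\rho(u)^*=y$ for all $u$, and $\|y-1\|\leq11\kappa$. The unitary $z$ in the polar decomposition of $y$ satisfies $\|z-1\|\leq22\kappa$ and $z\rho(u)z^*=\chi(u)$. Hence $\alpha=\Ad(z)\circ\rho$ maps $A$ into $B$. On the unitary group of $C$, the map $u\mapsto\chi(u)u^*$ is a character within $11\kappa$ of $1$, so it is trivial and $\alpha|_C=\mathrm{id}$.

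If $a\in A_1$ and $b\in B_1$ satisfy $\|a-b\|<\delta$, then $\|\rho(a)-b\|\leq\kappa$, and so $\|\alpha(a)-b\|\leq45\kappa$. It follows that $\|\alpha(a)-a\|\leq46\kappa\|a\|$ for all $a\in A$, and that $\alpha$ is onto by Riesz's lemma. Lemma \ref{implement} completes the proof.
\end{proof}

Finally we show that the trace cannot be omitted from Theorem \ref{tracial}. The same example shows that the isomorphism over $C$ in Theorem \ref{main} depends on commutativity, and not only on nuclearity, of $C$. The use of a bounded $2$-cocycle to deform a representation uniformly is familiar from Ulam stability \cite{BOT}. Here a central sequence upgrades closeness on the group to closeness of the unit balls.

\begin{thm}\label{example}
There are a simple separable unital nuclear C*-algebra $C$ and outer crossed products $C\subseteq B_t$, for $0\leq t<\pi$, inside one separable C*-algebra, such that
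\begin{equation}
d(B_s,B_t)\leq|s-t|,
\end{equation}
while for $s\neq t$ no isomorphism of $B_s$ onto $B_t$ is the identity on $C$.
\end{thm}

\begin{proof}
Let $\Gamma\subseteq PSL_2(\mathbb R)$ be the fundamental group of a closed hyperbolic surface of genus two, acting on the boundary circle $S=\mathbb R/\mathbb Z$. Lift each $g\in\Gamma$ to an increasing homeomorphism $\tilde g$ of $\mathbb R$, with $\tilde1=\mathrm{id}$. Then $\tilde g\tilde h=\widetilde{gh}+c(g,h)$ for an integer valued cocycle $c$. It represents the Euler class, whose value on the fundamental class is $\pm2$ (see \cite{Ghys}). The cocycles $e^{itc}$, for $0\leq t<\pi$, therefore have distinct classes in $H^2(\Gamma,\mathbb T)$.

Define $f_g\in C(S)$ by $f_g(x)=x-\tilde g^{-1}(x)$, and let $k(x,y)\in[0,1)$ be the fractional part of $x-y$. Each $\tilde g^{-1}$ is increasing and commutes with integer translations, so it preserves the integer part of $x-y$. Thus
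\begin{align}
f_g(x)+f_h(g^{-1}x)&=f_{gh}(x)+c(g,h),\label{euler1}\\
f_g(x)-f_g(y)&=k(x,y)-k(g^{-1}x,g^{-1}y).\label{euler2}
\end{align}

The algebra $C(S)\rtimes_r\Gamma$ is simple and nuclear \cite{AD1}. Let $C$ be its infinite tensor power, and let $\Gamma$ act on each factor by conjugation with the canonical unitaries. For $g\neq1$ choose a function in $C(S)$ which is moved by $g$. Its copies in successive factors form a central sequence which $g$ moves by a fixed amount, so the action on $C$ is outer. Form $Q=(C\otimes C(S))\rtimes_r\Gamma$ for the diagonal action, with canonical unitaries $U_g$, and put
\begin{equation}
V_g^t=(1\otimes e^{itf_g})U_g,\qquad B_t=C^*(C,\ V_g^t:g\in\Gamma).
\end{equation}
The unitary $V_g^t$ implements the action of $g$ on $C$, and $V_g^tV_h^t=e^{itc(g,h)}V_{gh}^t$ by \eqref{euler1}. The canonical expectation of $Q$ restricts to a faithful expectation of $B_t$ onto $C$. So $C\subseteq B_t$ is an outer crossed product.

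Let $a=\sum_ga_gV_g^s$ be a finite sum whose coefficients lie in the first $n-1$ tensor factors of $C$. As $n$ varies, such elements are dense in $B_s$. The copy of $C(S)$ in the $n$th factor and the algebra $1\otimes C(S)$ generate an equivariant copy of $C(S\times S)$, with coordinates $x$ and $y$ respectively, which commutes with each $a_g$. Use it to regard the Borel function $k$ as an element of $Q^{**}$. By \eqref{euler2},
\begin{equation}
b:=e^{i(s-t)k}\,a\,e^{-i(s-t)k}=\sum_ga_g\,e^{i(s-t)(f_g(x)-f_g(y))}V_g^s=\sum_ga_g\,e^{i(s-t)f_g(x)}V_g^t.
\end{equation}
Hence $b\in B_t$ and $\|b\|=\|a\|$. Since $\|k-1/2\|\leq1/2$, we have $\|b-a\|\leq|s-t|\,\|a\|$. By symmetry, $d(B_s,B_t)\leq|s-t|$.

If $\alpha:B_s\to B_t$ is an isomorphism fixing $C$, then $\alpha(V_g^s)(V_g^t)^*$ lies in $C'\cap B_t=\mathbb C1$ for each $g$. These scalars make $e^{isc}$ and $e^{itc}$ cohomologous, so $s=t$.
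\end{proof}

\end{document}
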